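# Fusion rules and the Verlinde formula at admissible level

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simple Lie algebra and every admissible level, we prove that conformal blocks of admissible highest weight modules form a vector bundle over the very stable parabolic bundles on nodal curves. The ranks factorize and satisfy a Verlinde formula in every genus. We compute the fusion ring from the fusion rules of ordinary modules and the Chern–Schwartz–MacPherson classes of Schubert cells in the affine Grassmannian. Along the way we prove that all admissible affine vertex algebras satisfy the strong identity condition.

## 1. Introduction

Let $\mathfrak g$ be a simple complex Lie algebra with simply connected group $G$ and Borel subgroup $B$. Let $k=-h^\vee+u/v$ be admissible, and let $V=V^k(\mathfrak g)/I$ be the simple affine vertex algebra.

Write $L(\lambda)$ for the simple level $k$ module of highest weight $\lambda\in\mathfrak h^*$, and $\bar L(\lambda)$ for its top space. Let $\mathrm{Adm}$ be the finite set of $\lambda$ for which $L(\lambda)$ is a $V$-module. Its dominant integral elements are called *ordinary*. Put $\lambda^*=-w_0\lambda$.

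At integral level, Tsuchiya, Ueno and Yamada [TUY] proved that conformal blocks form vector bundles whose ranks are governed by a fusion ring. At fractional level, Verlinde's $S$-matrix formula gives negative numbers. Describing the true fusion rules in general is an old open problem, recorded for example in [FP].

### Previous results

The best results I know are the following.

- For $\mathfrak{sl}_2$, Awata and Yamada [AY] found the fusion rules. Feigin and Malikov [FM] realized them on generic parabolic bundles and proved factorization in all genera.
- Furlan, Ganchev and Petkova [FGP] derived fusion rules for $\mathfrak{sl}_3$ at the levels $-3+3/v$. There are partial results for $\mathfrak{sl}_4$ at irrational level [FP].
- For general $\mathfrak g$ in genus one, Arakawa, van Ekeren and Li [AvEL] proved that the vacuum blocks have dimension $|\mathrm{Adm}|$.
- For general $\mathfrak g$ in genus zero, Alekseev and Liu [AL] proved local freeness and factorization for *ordinary* modules, using *partial* strong identity elements.
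- Ordinary modules form a braided tensor category [CHY]. For simply laced $\mathfrak g$, its fusion rules $n_{\lambda\mu}^\nu$ are those of the integrable level $u-h^\vee$ [C].

### New results

A *parabolic bundle* consists of:

- a connected projective nodal curve $C$ of arithmetic genus $g$;
- distinct smooth points $p_1,\dots,p_n$, with at least one on each irreducible component;
- a $G$-bundle $E$ with a flag (a $B$-reduction) at each $p_i$.

For $\boldsymbol\lambda\in\mathrm{Adm}^n$, the space of coinvariants, dual to the space of conformal blocks, is
$$\mathbb V(\boldsymbol\lambda)=M/\mathfrak g_{\rm out}M,\qquad M=\bigotimes_iL(\lambda_i),\qquad \mathfrak g_{\rm out}=\Gamma(C\setminus\{p_i\},\operatorname{ad}E).$$
A *Higgs field* is a section of $\operatorname{ad}E\otimes\omega_C(\sum p_i)$ whose residues at the $p_i$ lie in the nilradicals of the flags. The parabolic bundle is *very stable* if it has no nonzero nilpotent Higgs field.

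**Theorem A.**

1. The very stable locus is open in the stack of parabolic bundles, and is nonempty over every smooth pointed curve. On this locus, nodal curves included, $\mathbb V(\boldsymbol\lambda)$ is a vector bundle of constant finite rank $N_g(\boldsymbol\lambda)$.

2. We have $N_g(\boldsymbol\lambda,0)=N_g(\boldsymbol\lambda)$, $N_0(\lambda,\mu)=\delta_{\mu,\lambda^*}$, and
$$N_{g+1}(\boldsymbol\lambda)=\sum_{\mu\in\mathrm{Adm}}N_g(\boldsymbol\lambda,\mu,\mu^*),\qquad N_{g+g'}(\boldsymbol\lambda,\boldsymbol\lambda')=\sum_{\mu\in\mathrm{Adm}}N_g(\boldsymbol\lambda,\mu)N_{g'}(\boldsymbol\lambda',\mu^*).$$

3. The rule $[\lambda][\mu]=\sum_\nu N_0(\lambda,\mu,\nu^*)[\nu]$ makes $F=\mathbb Z[\mathrm{Adm}]$ a commutative ring with unit $[0]$, and $F\otimes\mathbb C$ is semisimple. With $\omega=\sum_\mu[\mu][\mu^*]$,
$$N_g(\boldsymbol\lambda)=\sum_{\psi}\psi([\lambda_1])\cdots\psi([\lambda_n])\,\psi(\omega)^{g-1},$$
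where $\psi$ runs over the ring homomorphisms $F\to\mathbb C$.

To describe $F$, let $\widehat W$ be the affine Weyl group, acting on $\mathfrak h^*$ by the level $k$ dot action. For $\xi\in\widehat W\cdot\mathrm{Adm}$, there is a unique $w$ in the integral Weyl group of $\xi+k\Lambda_0$ with $w\cdot\xi\in\mathrm{Adm}$. Put $[\xi]=(-1)^{\ell(w)}[w\cdot\xi]$.

Let $\widehat W^0$ be the set of minimal representatives of $\widehat W/W$. It indexes the Iwahori orbits $X_y$ in $\mathrm{Gr}=G((t))/G[[t]]$. The Chern–Schwartz–MacPherson class $c_y=c_*(1_{X_y})$ equals $[\overline{X_y}]$ plus lower terms. So these classes form a basis of $H_*(\mathrm{Gr},\mathbb Z)$, and the Pontryagin product defines integers by
$$c_y\,c_{y'}=\sum_w a_{y,y'}^w\,c_w .$$

**Theorem B.** For ordinary $\lambda,\mu$ and $y,y'\in\widehat W^0$,
$$[y\cdot\lambda]\,[y'\cdot\mu]=\sum_{w\in\widehat W^0}\ \sum_{\nu\text{ ordinary}}(-1)^{\ell(y)+\ell(y')-\ell(w)}\,a_{y,y'}^w\,n_{\lambda\mu}^\nu\,[w\cdot\nu].$$
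Moreover $[\sigma\cdot\xi]=[\sigma\cdot0][\xi]$ for all $\xi\in\mathrm{Adm}$ and all $\sigma$ of length zero in the extended affine Weyl group.

Every element of $\mathrm{Adm}$ has the form $\sigma y\cdot\lambda$ with $\lambda$ ordinary, so Theorem B gives all products in $F$. The ordinary fusion rules are an input, and I do not recompute them. Thus $F$ is completely determined at all admissible levels in types $ADE$, by [C]. It is also completely determined in every type at the boundary levels $u=h^\vee$, where $0$ is the only ordinary weight.

**Theorem C.** $V$ satisfies the strong identity condition of Damiolini, Gibney and Krashen [DGK].

Section 8 shows that the restriction to very stable bundles in Theorem A cannot be dropped.

### Method

Arakawa, Creutzig and Kawasetsu [ACK, §4] study modules through the *simple* vertex algebra. Their key step transports the semisimplicity of category $\mathcal O$ to other modules. It shows that the universal $V$-module induced from a simple weight module is simple, so that extensions are decided on top spaces.

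We apply this idea to the module induced from the whole Zhu algebra, with the Bernstein–Gelfand equivalence in place of twisted localization. This gives Theorem C, which supplies the element needed to sew a node. The geometric framework follows [TUY] and [FM].

## 2. Results we use

**(F1)** [A16] The set $\mathrm{Adm}$ consists of those $\lambda$ for which $\lambda+k\Lambda_0$ is regular dominant, with integral root system conjugate to that of $k\Lambda_0$ under the extended affine Weyl group. Every $V$-module in category $\mathcal O$ is semisimple. In particular, highest weight $V$-modules are simple.

It follows that $\mathrm{Adm}$ is stable under diagram automorphisms. It is also stable under $\lambda\mapsto s_i\cdot\lambda$ when the affine simple root $\alpha_i$ is not integral for $\lambda$.

**(F2)** [AvE, Theorem 3.4] The Zhu algebra $A$ of $V$ is the product of the distinct algebras $A_\lambda=U(\mathfrak g)/\operatorname{Ann}\bar L(\lambda)$, $\lambda\in\mathrm{Adm}$.

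**(F3)** [A15] The zero set of the image of $I$ in $V^k/C_2(V^k)=\operatorname{Sym}\mathfrak g$ lies in the nilpotent cone.

**(F4)** Let $\lambda$ be a regular dominant weight of $\mathfrak g$, not necessarily integral. Let $\bar M(\lambda)$ be its Verma module, $W_\lambda$ its integral Weyl group, and $\Lambda$ the weight lattice. Then
$$\operatorname{ch}\bar L(\lambda)=\sum_{w\in W_\lambda}(-1)^{\ell(w)}\operatorname{ch}\bar M(w\cdot\lambda)$$
by [J]. By [BG, Theorem 5.9], the functor $T=-\otimes_{U(\mathfrak g)}\bar M(\lambda)$ is an equivalence from finitely generated Harish-Chandra bimodules with the right central character of $\bar M(\lambda)$ to modules in $\mathcal O$ with weights in $\lambda+\Lambda$. It matches ideals with submodules of $\bar M(\lambda)$, so $T(A_\lambda)=\bar L(\lambda)$.

## 3. Proof of Theorem C

Write $x(n)=x\otimes t^n$. Let $P=\bigoplus_{d\ge0}P_d$ be the largest $V$-module quotient of the level $k$ module induced from the $\mathfrak g$-module $U(\mathfrak g)$. Then $P_0=A$, and $P$ is a $(\widehat{\mathfrak g},A)$-bimodule. Exchanging left and right by the anti-involution $x(n)\mapsto-x(-n)$ gives an $(A,\widehat{\mathfrak g})$-bimodule $P'$.

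There is an $A$-bilinear pairing $P'\times P\to A$ with $\langle1,1\rangle=1$ and $\langle m'x,m\rangle=\langle m',xm\rangle$. Different degrees are orthogonal. The mode transition algebra of [DGK] is $P\otimes_AP'$, with product
$$(m\otimes m')\star(n\otimes n')=m\langle m',n\rangle\otimes n'.$$
The strong identity condition asks for elements $\Omega_d\in P_d\otimes_AP'_d$ which act as left identities on $P_d\otimes_AP'$ and as right identities on $P\otimes_AP'_d$.

**Lemma 1.** If $\lambda\in\mathrm{Adm}$ and $D$ is a finite-dimensional $\mathfrak g$-module, the bimodule $D\otimes A_\lambda$ is semisimple.

*Proof.* By (F4), it suffices to show that $D\otimes\bar L(\lambda)$ is semisimple. Since $\operatorname{ch}D$ is $W$-invariant, the character of this module is
$$\sum_\beta\dim D_\beta\sum_{w\in W_\lambda}(-1)^{\ell(w)}\operatorname{ch}\bar M(w\cdot(\lambda+\beta)).$$
Each inner sum is zero or $\pm\operatorname{ch}\bar L(\mu)$ with $\mu$ regular dominant. So all composition factors have dominant highest weights. Such simple modules have no nonsplit extensions in $\mathcal O$, because their Verma modules are projective and distinct ones lie in distinct blocks. ∎

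Let $D_d$ be the part of $U(t\mathfrak g[t])$ of degree $d$ in $t$. Consider the bimodule map
$$\gamma:P_d\to\operatorname{Hom}(D_d,A)=D_d^*\otimes A,\qquad\gamma(m)(a)=am.$$

**Lemma 2.** The map $\gamma$ is a split injection.

*Proof.* By (F2), we may treat each summand $P_dA_\lambda$ separately. It is a finitely generated Harish-Chandra bimodule. The module
$$\bigoplus_dT(P_dA_\lambda)=P\otimes_A\bar L(\lambda)$$
is a highest weight $V$-module, so it equals $L(\lambda)$ by (F1). Hence $T(\gamma)$ is the natural map $L(\lambda)_d\to\operatorname{Hom}(D_d,\bar L(\lambda))$. This map is injective because $L(\lambda)$ is simple. So $\gamma$ is injective by (F4), and it splits by Lemma 1. ∎

Let $r$ be a retraction of $\gamma$. Let $a_j$ be a basis of $D_d$, with dual basis $a_j^*$. Put
$$\Omega_d=\sum_jr(a_j^*\otimes1)\otimes(1\cdot a_j).$$
For $m\in P_d$ we have $\sum_jr(a_j^*\otimes1)\,(a_jm)=r\gamma(m)=m$. So $\Omega_d$ is a left identity. By symmetry there is a right identity $\Omega_d'$, and $\Omega_d=\Omega_d\star\Omega_d'=\Omega_d'$. This proves Theorem C. ∎

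Set $\Omega_d=0$ for $d<0$. Then
$$x(n)\Omega_d=\Omega_{d-n}\star(x(n)\Omega_d)=(\Omega_{d-n}x(n))\star\Omega_d=\Omega_{d-n}x(n).$$
So the series $\Omega(\epsilon)=\sum_d\epsilon^d\Omega_d$ satisfies
$$x(n)\,\Omega(\epsilon)=\epsilon^n\,\Omega(\epsilon)\,x(n).\tag{1}$$

## 4. Coinvariants

Choose formal coordinates at the $p_i$, and formal trivializations of $E$ taking the flags to $B$. Choose a connection on $E$ over the affine curve $U=C\setminus\{p_i\}$, with local forms $d+a_i$. By the residue theorem,
$$X\mapsto X+c(X)K,\qquad c(X)=-\sum_i\operatorname{Res}_{p_i}(a_i,X),$$
lifts $\mathfrak g_{\rm out}$ to the central extension. The lift is unique because $\mathfrak g_{\rm out}$ is perfect.

Changes of coordinates and trivializations act on $L(\lambda_i)$ through the Sugawara and Iwahori actions, which we normalize to fix the highest weight vector. So $\mathbb V(\boldsymbol\lambda)$ is a quasi-coherent sheaf, compatible with base change, on the smooth stack of parabolic bundles.

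### Finiteness

Let $\mathfrak i=\mathfrak b+t\mathfrak g[[t]]$. Its annihilator under the residue pairing is $\mathfrak i^\perp=(t^{-1}\mathfrak n+\mathfrak g[[t]])dt$.

**Lemma 3.** Let $R$ be a Noetherian $\mathbb C$-algebra. Let $\mathfrak a\subset\bigoplus_i\mathfrak g\otimes R((t_i))$ be an $R$-submodule with an $R$-linear lift to the central extension. Suppose that the cokernel $H$ of
$$\mathfrak a\to R\otimes\bigoplus_i\mathfrak g((t_i))/\mathfrak i$$
is finitely generated. Call a geometric point of $\operatorname{Spec}R$ *good* if, at that point, no nonzero tuple of nilpotent elements $\theta_i\in\mathfrak i^\perp$ annihilates $\mathfrak a$. Then the good points form an open set, and $(R\otimes M)/\mathfrak a(R\otimes M)$ is coherent on it.

*Proof.* Give $M$ the PBW filtration. The associated graded module of the coinvariants is a quotient of $\operatorname{Sym}_RH$.

Let $Q\in(\operatorname{Sym}\mathfrak g)^G$ be homogeneous of positive degree. By (F3), for some power $Q^m$, of degree $d$ say, the ideal $I$ contains a vector of conformal weight $d$ of the form
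$$Q^m(x(-1))\mathbf 1+(\text{monomials with fewer than }d\text{ factors}).$$
All its modes kill the highest weight vector of $L(\lambda_i)$. The symbols of these relations are the Laurent coefficients of $Q^m(\theta_i(t_i))$.

Let $S$ be the quotient of $\operatorname{Sym}_RH$ by all these symbols. The good locus is the complement of the image of the projective morphism $\operatorname{Proj}S\to\operatorname{Spec}R$. So it is open, and $S$ is a finite module over it. ∎

For a family of parabolic bundles, $H=H^1(C,\mathfrak p)$, where $\mathfrak p\subset\operatorname{ad}E$ is the sheaf of sections preserving the flags. By Serre duality, "good" then means "very stable".

### Smooth curves

**Lemma 4.** Very stable parabolic bundles exist on every smooth pointed curve. On the locus of very stable bundles on smooth curves, $\mathbb V(\boldsymbol\lambda)$ is locally free of constant rank.

We define $N_g(\boldsymbol\lambda)$ to be this rank.

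*Proof.* Existence follows by Ginzburg's argument [G]. A nilpotent Higgs field $\theta$ takes values in the nilradical of some $B$-reduction $E_B$. Indeed, such a reduction exists at the generic point of $C$ and extends by properness.

The stack of $B$-bundles with flags in fixed relative positions is smooth. Its tangent space is $H^1(C,\operatorname{ad}E_B\cap\mathfrak p)$, and $\theta$ annihilates the image of this space in $H^1(C,\mathfrak p)$. Thus every bundle that is not very stable is a critical value of one of countably many morphisms from smooth stacks of finite type. By generic smoothness, a very general bundle is very stable.

Now take a family over an Artinian local ring $(R,\mathfrak m)$ with smooth closed fibre. Since $U$ is smooth and affine, the deformation of $(U,E|_U)$ is trivial. So $\mathfrak g_{\rm out}$ is obtained from the constant family by exponentials of elements of $\mathfrak m\otimes(\operatorname{Der}\mathbb C((t_i))\ltimes\mathfrak g((t_i)))$.

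These exponentials act on $R\otimes M$ by the Sugawara construction. They respect the lifts of $\mathfrak g_{\rm out}$, by uniqueness. Hence the coinvariants are free over $R$. Together with Lemma 3, this gives local freeness. The rank is constant because the stack is irreducible, $G$ being simply connected. ∎

### Null vectors decouple

The next lemma is a form of propagation of conformal blocks; compare [FB, Chapter 9].

**Lemma 5.** Let $C$ be smooth. Let $N$ carry commuting level $k$ actions $\rho_1,\dots,\rho_n$ of $\widehat{\mathfrak g}$, each compatible with some $\mathbb Z_{\ge0}$-grading. Write $Y_j$ for the corresponding vertex operators. If $\rho_1$ makes $N$ a $V$-module, then every $\mathfrak g_{\rm out}$-invariant functional $\varphi$ kills $Y_j(a,z)N$ for all $j$ and all $a\in I$.

*Proof.* Changes of coordinates and trivializations that are trivial to leading order are implemented by operators preserving all submodules. So we may assume that the coordinates are $z_j=\zeta-\zeta(p_j)$ for one rational function $\zeta$, and that the trivializations come from one rational trivialization of $E$.

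We claim that, for $a\in V^k$ and $m\in N$, the series $\varphi(Y_j(a,z_j)m)$ for $j=1,\dots,n$ are the expansions of a single rational function on $C$. For $a\in I$ the first series vanishes, so the claim implies the lemma.

We use induction on the conformal weight of $a$. The case $a=\mathbf 1$ is clear. Let $a=x(-r)b$ with $r\ge1$. Since $U\times U$ is affine, there is a section $S(p',p)$ of $\mathrm{pr}_1^*\operatorname{ad}E$, regular off the diagonal, whose expansion along the diagonal is
$$\sum_{l\ge-r}S_l(p)\,(\zeta(p')-\zeta(p))^l,\qquad S_{-r}=fx.$$
Here the $S_l$ are rational $\mathfrak g$-valued functions and $f$ is a nonzero rational function.

Expanding in $p$ at $p_j$ gives $S=\sum_dX_d(p')z_j^d$ with $X_d\in\mathfrak g_{\rm out}$. Expanding in $p'$ at $p_i$ gives a series $S^i$ with $\rho_i(S^i)m\in N\otimes\mathcal O(U)$. The Jacobi identity reads
$$\sum_lY_j(S_l(l)b,z_j)m=\sum_dz_j^d\rho_j(X_d)Y_j(b,z_j)m-Y_j(b,z_j)\rho_j(S^j)m.$$
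For $i\ne j$, the two expansions of $S$ at $(p_i,p_j)$ agree. So invariance of $\varphi$ gives
$$\sum_l\varphi\big(Y_j(S_l(l)b,z_j)m\big)=-\sum_i\varphi\big(Y_j(b,z_j)\rho_i(S^i)m\big)-k\Big(\sum_dc(X_d)z_j^d\Big)\varphi\big(Y_j(b,z_j)m\big).$$

The forms $a_i$ are expansions of one rational form. By the residue theorem, $c$ is therefore a combination of jets at finitely many points of $U$. Hence $\sum_dc(X_d)z_j^d$ is the expansion of a rational function independent of $j$. By induction, every term other than $f\,\varphi(Y_j(a,z_j)m)$ has this property. So that term has it too. ∎

### Adding points

Let $\tilde C$ be smooth, possibly disconnected, with $\tilde U=\tilde C\setminus\{p_i\}$ affine. Let $q_1,\dots,q_r\in\tilde U$ be distinct. By Harder's theorem, $E$ is trivial on $\tilde U$. We can prescribe the trivialization at the $q_j$, because $G$ is generated by root subgroups and so $G(\tilde U)\to G^r$ is surjective. We define all lifts using the trivial connection.

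For a subalgebra $\mathfrak l\subset\mathfrak g^r$, let $\mathfrak g_{\mathfrak l}$ be its preimage in $\mathfrak g(\tilde U)$. Induce the $\mathfrak g^r$-module $U(\mathfrak g^r)/U(\mathfrak g^r)\mathfrak l$ to $r$ copies of $\widehat{\mathfrak g}$ at level $k$. Let $Q_{\mathfrak l}$ be the largest quotient that is a $V$-module for each copy, and let $1$ denote its generator.

**Lemma 6.** The map $m\mapsto m\otimes1$ induces an isomorphism
$$M/\mathfrak g_{\mathfrak l}M\cong(M\otimes Q_{\mathfrak l})\big/\mathfrak g(\tilde U\setminus\{q_j\})(M\otimes Q_{\mathfrak l}).$$
Moreover:

- (a) If $\mathfrak l=\mathfrak g$, then $Q_{\mathfrak l}=V$.
- (b) If $\mathfrak l\subset\mathfrak g^2$ is the diagonal, then $Q_{\mathfrak l}=P\otimes_AP'$. The second copy of $x(n)$ acts by $m'\mapsto-m'x(-n)$.
- (c) If $\mathfrak l=\mathfrak b\times_{\mathfrak h}\mathfrak b^-$, then $Q_{\mathfrak l}=\bigoplus_{\mu\in\mathrm{Adm}}L(\mu)\otimes L(\mu)^\vee$, with $1=\sum_\mu v_\mu\otimes v_\mu^*$.

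Here $v_\mu$ is the highest weight vector. The contragredient module $L(\mu)^\vee$ is $L(\mu^*)$ attached to the flag $B^-$.

*Proof.* With the induced module in place of $Q_{\mathfrak l}$, the isomorphism is Frobenius reciprocity, because functions on $\tilde U\setminus\{q_j\}$ have arbitrary polar parts and constant terms at the $q_j$. Lemma 5, applied to each component, lets us pass to $Q_{\mathfrak l}$. Parts (a) and (b) follow from the definitions.

In (c), the generator is killed by $\mathfrak n+t\mathfrak g[t]$ in the first action. So the centre of $U(\mathfrak g)$ acts on it through the Harish-Chandra homomorphism. By (F2), the centre also acts through a reduced quotient supported at finitely many regular central characters. The map $\mathfrak h^*\to\mathfrak h^*/W$ is étale over these. Hence the generator is a finite sum of weight vectors, of weights $(\mu,-\mu)$.

By (F1), each such vector generates $L(\mu)\otimes L(\mu)^\vee$ with $\mu\in\mathrm{Adm}$. Conversely, each of these modules is a quotient of $Q_{\mathfrak l}$. ∎

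## 5. Proof of Theorem A

We use the following criterion twice. A finitely generated $\mathbb C[[\epsilon]]$-module is free if every functional on its special fibre lifts to a homomorphism to $\mathbb C[[\epsilon]]$.

### Part 1: smoothing the nodes

By Lemmas 3 and 4, and because the stack is reduced, it remains to show that $\dim\mathbb V(\boldsymbol\lambda)=N_g(\boldsymbol\lambda)$ at a very stable bundle on a nodal curve. We write the argument for one node. For several nodes, smooth them all with the same parameter and use one copy of $\Omega(\epsilon)$ for each.

Let $\tilde C$ be the normalization, and let $q_\pm$ be the preimages of the node, with coordinates $z,w$. Trivialize $E$ on $\tilde U$ compatibly with the gluing.

Let $C_R$ be the standard smoothing $zw=\epsilon$ over $R=\mathbb C[[\epsilon]]$, as in [TUY, DGK]. A function on $U_R=C_R\setminus\{p_i\}$ has an expansion $\sum_d\epsilon^df_d$ with $f_d\in\mathcal O(\tilde U\setminus\{q_\pm\})$. At $q_+$ and $q_-$ this series equals $\Phi(z,\epsilon/z)$ and $\Phi(\epsilon/w,w)$ respectively, for some $\Phi\in\mathbb C[[z,w]]$.

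Extend $E$ by taking the trivial bundle on $U_R$ and keeping the transition functions at the $p_i$. By Lemma 3, $\mathbb V_R$ is finitely generated and the generic fibre is very stable. The generic curve is smooth, so $\mathbb V_R$ has rank $N_g(\boldsymbol\lambda)$.

Let $\varphi$ be a functional on the special fibre. By Lemma 6(b), it extends to an invariant functional $\tilde\varphi$ on $M\otimes(P\otimes_AP')$. Put
$$\varphi_\epsilon(m)=\tilde\varphi(m\otimes\Omega(\epsilon)).$$
By (1), the element $x\otimes z^aw^b$ sends $\Omega(\epsilon)$ to
$$\epsilon^b\,x(a-b)\,\Omega(\epsilon)-\epsilon^a\,\Omega(\epsilon)\,x(a-b)=0.$$
So $\varphi_\epsilon$ is invariant under $\mathfrak g(U_R)$, and it lifts $\varphi$. Hence $\mathbb V_R$ is free, which proves Part 1.

### Part 2: degenerating the gluing

The identity $N_g(\boldsymbol\lambda,0)=N_g(\boldsymbol\lambda)$ is Lemma 6(a).

The generic two-pointed bundle on $\mathbb P^1$ is trivial, with opposite flags at $0$ and $\infty$. Its blocks are the $\mathfrak g[t,t^{-1}]$-invariant pairings between $L(\lambda)$ and $L(\mu^*)^\vee$. So $N_0(\lambda,\mu)=\delta_{\mu,\lambda^*}$.

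For factorization, let $\tilde C$ be smooth, either connected or with two components. Take a very stable parabolic bundle on it with flags at the $p_i$ and at two further points $q_\pm$. In the disconnected case, put $q_\pm$ on different components. Trivialize on $\tilde U$ so that the flags at $q_+$ and $q_-$ are $B$ and $B^-$.

Grade $\mathfrak g$ by height. Let $\mathfrak l_\epsilon\subset\mathfrak g^2[\epsilon]$ be the subbundle spanned by
$$(x,\epsilon^dx)\quad(\operatorname{ht}x=d\ge0),\qquad(\epsilon^{-d}x,x)\quad(\operatorname{ht}x=d<0).$$
Apply Lemma 3 to its preimage $\mathfrak a\subset\mathfrak g(\tilde U)[\epsilon]$. The module $H$ is finitely generated, since $\mathfrak a$ contains all sections vanishing at $q_\pm$.

For $\epsilon\ne0$, $\mathfrak l_\epsilon$ is the graph of an inner automorphism. So the fibre of $\mathfrak a$ is $\mathfrak g_{\rm out}$ for a bundle on the nodal curve obtained by identifying $q_\pm$.

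At $\epsilon=0$ we get $\mathfrak l_0=\mathfrak b\times_{\mathfrak h}\mathfrak b^-$. A tuple in $(\mathfrak i^\perp)^n$ annihilating $\mathfrak g_{\mathfrak l_0}$ extends to a form on $\tilde C$ with at most simple poles at $q_\pm$, and with residues there in $\mathfrak b$ and $\mathfrak b^-$. If the form is nilpotent, these residues lie in $\mathfrak n$ and $\mathfrak n^-$. It then vanishes by very stability. So $0$ is a good point.

The coinvariants are therefore coherent near $0$. By Part 1, their generic rank is the left side of the factorization formula. By Lemma 6(c), the dimension of their fibre at $0$ is the right side.

It remains to prove freeness at $0$. Consider the following series with coefficients in the top space of $Q_{\mathfrak l_0}$:
$$\Xi(\epsilon)=\sum_{\mu\in\mathrm{Adm}}\sum_\beta\epsilon^{\operatorname{ht}\beta}\,\mathrm{id}_{\bar L(\mu)_{\mu-\beta}}.$$
We have $\Xi(0)=1$. For $x$ of height $d$ we have $(x\otimes1)\Xi=-\epsilon^d(1\otimes x)\Xi$, so $\mathfrak l_\epsilon$ kills $\Xi$. As before, $m\mapsto\tilde\varphi(m\otimes\Xi(\epsilon))$ lifts any functional $\varphi$ on the special fibre. This proves Part 2.

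### Part 3: the Verlinde formula

This step is formal, as in [Be]. Factoring the four-point rank in two ways gives associativity. The involution $*$ comes from a diagram automorphism, so it is a ring automorphism.

Let $\tau(x)$ be the coefficient of $[0]$ in $x$. Then $\tau([\lambda][\mu^*])=\delta_{\lambda\mu}$. So multiplication by $[\lambda^*]$ is the transpose of multiplication by $[\lambda]$. These are commuting normal operators, hence $F\otimes\mathbb C$ is semisimple. Also $\omega$ acts as a positive definite operator, so it is invertible over $\mathbb C$.

Part 2 gives $N_g(\boldsymbol\lambda)=\tau([\lambda_1]\cdots[\lambda_n]\omega^g)$. Finally, $\tau(x\omega)$ is the trace of multiplication by $x$, which is $\sum_\psi\psi(x)$. ∎

## 6. Proof of Theorem B

Define an action of $\widehat W$ on the group $F$ by $y*[\xi]=(-1)^{\ell(y)}[y\cdot\xi]$. For $\lambda\in\mathrm{Adm}$,
$$s_i*[\lambda]=\begin{cases}[\lambda]&\text{if }\alpha_i\text{ is integral for }\lambda,\\-[s_i\cdot\lambda]&\text{otherwise.}\end{cases}$$
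We extend $N_0$ multilinearly to $F^3$.

### Step 1: constructible functions

Let $\mathcal B$ be the stack of $G$-bundles on $\mathbb P^1$ with flags at $p_1,p_2,p_3$. Let $\mathcal B_3$ be the stack with a flag at $p_3$ only.

By Beilinson–Bernstein localization [FB, Chapters 17–18], $\mathbb V(\lambda,\mu,\nu)$ is a coherent twisted $D$-module on $\mathcal B$. Equivalently, it is a monodromic $D$-module on the torus torsor defined by the flags and the determinant line bundle.

If $\lambda$ and $\mu$ are ordinary, their modules are $G[[t]]$-integrable, so this $D$-module descends to $\mathcal B_3$. By the Birkhoff decomposition, each quasi-compact open substack of $\mathcal B_3$ is a quotient of a smooth variety by a group with finitely many orbits. So in this case the $D$-module is regular holonomic.

Whenever $\mathbb V(\lambda,\mu,\nu)$ is regular holonomic, let $\chi_{\lambda,\mu,\nu}$ be the stalkwise Euler characteristic of its de Rham complex. We normalize so that a connection of rank $r$ gives $r$. This function is constant along the torus fibres, so it is a constructible function on $\mathcal B$. Its generic value is $N_0(\lambda,\mu,\nu)$. We extend this notation linearly as well.

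### Step 2: simple reflections

For $E\in\mathcal B$, let $\mathbb P_i(E)\cong\mathbb P^1$ be the line of modifications of $E$ at $p_1$ by the $i$-th minimal parahoric subgroup. It contains $E$. Integrals with $d\chi$ are taken with respect to the Euler characteristic.

**Lemma 7.** Suppose that $\mathbb V(\lambda,\mu,\nu)$ is regular holonomic. If $\alpha_i$ is not integral for $\lambda$, then $\mathbb V(s_i\cdot\lambda,\mu,\nu)$ is regular holonomic too. In all cases,
$$\chi_{s_i*[\lambda],\mu,\nu}(E)=\int_{\mathbb P_i(E)\setminus\{E\}}\chi_{\lambda,\mu,\nu}\,d\chi .$$

*Proof.* If $\alpha_i$ is integral, then $L(\lambda)$ is integrable for the corresponding $SL_2$. So the integrand is constant on $\mathbb P_i(E)$, and the formula follows from $\chi(\mathbb A^1)=1$.

Suppose that $\alpha_i$ is not integral. Put $L=L(\lambda)$. The Chevalley generator $f=f_i$ acts injectively on $L$. Let $\dot s\in G((t))$ represent $s_i$, and trivialize $E$ near $p_1$. The points of $\mathbb P_i(E)\setminus\{E\}$ are obtained by regluing with $\dot s\exp(-xf)$, for $x\in\mathbb A^1$.

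So the restriction of $\mathbb V$ to this line is the module of coinvariants formed with $L[x]$ in place of $L$, where $a\in\widehat{\mathfrak g}$ acts on $L[x]$ as $e^{x\operatorname{ad}f}\operatorname{Ad}(\dot s^{-1})a$. The connection along the line is $\nabla=\partial_x-f$, which commutes with this action. The map
$$x^jm\mapsto j!\,f^{-j-1}m$$
identifies $\operatorname{coker}\nabla$ with $L[f^{-1}]/L$, twisted by $\dot s$. It is equivariant by the identity
$$af^{-j-1}=\sum_{l\ge0}\binom{j+l}{l}f^{-j-l-1}(\operatorname{ad}f)^l(a).\tag{2}$$

We claim that $\operatorname{coker}\nabla\cong L(s_i\cdot\lambda)$. The Verma module of weight $\lambda$ is parabolically induced from a simple Verma module of the $i$-th $\mathfrak{sl}_2$. Localization commutes with this induction. So the same construction turns it into the Verma module of weight $s_i\cdot\lambda$. Hence $\operatorname{coker}\nabla$ is a nonzero highest weight module of that weight. It is a $V$-module by (2), because $\operatorname{ad}f$ acts locally nilpotently on the span of the modes of $I$. The claim follows from (F1).

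Taking coinvariants commutes with cokernels. The identification above does not depend on $E$, and it is equivariant for $\widehat{\mathfrak g}$, whose action defines the $D$-module structures. Therefore
$$\mathbb V(s_i\cdot\lambda,\mu,\nu)=\mathcal H^0\big(\mathrm{pr}_{1*}\mathrm{pr}_2^*\,\mathbb V(\lambda,\mu,\nu)\big).$$
Here $\mathrm{pr}_1,\mathrm{pr}_2$ are the projections from the stack of pairs $(E,E')$ with $E'\in\mathbb P_i(E)\setminus\{E\}$.

The functor $\mathrm{pr}_{1*}\mathrm{pr}_2^*$ is the intertwining functor of [BB] for a nonintegral root. It preserves regular holonomicity, and it is exact. Indeed, its kernel has nontrivial monodromy around the diagonal, so the $!$- and $*$-direct images agree, and $\mathrm{pr}_1$ is affine.

So we may drop $\mathcal H^0$, and compute stalks by compactly supported cohomology along the fibres. The fibres have dimension one, which contributes a sign:
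$$\chi_{s_i\cdot\lambda,\mu,\nu}(E)=-\int_{\mathbb P_i(E)\setminus\{E\}}\chi_{\lambda,\mu,\nu}\,d\chi.\qquad∎$$

From now on $\lambda$ and $\mu$ are ordinary. We regard $\phi=\chi_{\lambda,\mu,\nu}$ as a function on $\mathcal B_3$. Let $h:\mathrm{Gr}\times\mathrm{Gr}\to\mathcal B_3$ be given by modifying the trivial bundle at $p_1$ and $p_2$.

A general point of $\mathcal B$ is the trivial bundle with flags $(g_1B,g_2B,B)$. Apply Lemma 7 along reduced words for $y$ at $p_1$ and for $y'$ at $p_2$. The chains of modifications that occur are parametrized by $g_1X_y\times g_2X_{y'}$. So, for general $g_1,g_2\in G$,
$$N_0(y*[\lambda],\,y'*[\mu],\,\nu)=\int_{g_1X_y\times g_2X_{y'}}h^*\phi\,d\chi.\tag{3}$$

### Step 3: characteristic classes

For a constructible function $\phi$ on a smooth variety $Y$, the Segre–MacPherson class is $s(\phi)=c(TY)^{-1}c_*(\phi)$. Schürmann's theorem [S] says that this class commutes with pullback along morphisms of smooth varieties that are transversal to a Whitney stratification adapted to $\phi$.

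Fix a large quasi-compact open substack $\mathcal B_3^\circ\subset\mathcal B_3$. Finite-dimensional approximations of this quotient stack define a class $s(\phi)\in\prod_jH^j(\mathcal B_3^\circ)$, as in [O]. The orbits form a Whitney stratification. Apply Schürmann's theorem on the approximations. For any morphism $e:Z\to\mathcal B_3^\circ$ from a smooth projective variety, transversal to the orbits, it gives
$$\int_Ze^*\phi\,d\chi=\big\langle s(\phi),\,e_*(c(TZ)\cap[Z])\big\rangle.\tag{4}$$

Compactify $g_1X_y\times g_2X_{y'}$ by the product $Z$ of two Bott–Samelson varieties. These parametrize chains in which steps may be stationary. For a set $J$ of steps, let $Z_J\subset Z$ be the smooth subvariety where those steps are stationary.

For general flags, each map $Z_J\to\mathcal B_3$ is transversal to the orbits. To see this, let the initial point of the chain vary. The stack of all chains is an iterated $\mathbb P^1$-bundle over $\mathcal B$ through either endpoint. So its map to $\mathcal B_3$ through the final point is smooth, and the preimage of each orbit is smooth. Generic smoothness of the maps from these preimages to the initial point gives the transversality.

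The indicator function of the open cell is $\sum_J(-1)^{|J|}1_{Z_J}$. By functoriality of $c_*$, the class $\sum_J(-1)^{|J|}c(TZ_J)\cap[Z_J]$ pushes forward to $c_y\times c_{y'}$. Translation by $(g_1,g_2)$ does not affect this, because $G$ is connected. So (3) and (4) give
$$N_0(y*[\lambda],\,y'*[\mu],\,\nu)=\langle s(\phi),\,h_*(c_y\times c_{y'})\rangle .$$

The stack $\mathcal B_3$ has the homotopy type of the space of maps $(S^2,p_3)\to(BG,BB)$ [AB], and $\mathrm{Gr}\simeq\Omega^2BG$. In these terms, $h$ inserts two based maps into disjoint discs of $S^2$. This is the product on $\Omega^2BG$. Hence $h_*(a\times b)=h_{1*}(ab)$, where $h_1$ modifies at $p_1$ only. For the finitely many classes we need, this identity already holds in a large enough $\mathcal B_3^\circ$. We conclude that
$$N_0(y*[\lambda],\,y'*[\mu],\,\nu)=\langle h_1^*s(\phi),\,c_yc_{y'}\rangle.\tag{5}$$

### Step 4: the product formula

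Expand $c_yc_{y'}$ in (5), and apply (5) again to the pairs $(w,1)$. Since $\nu$ is arbitrary,
$$(y*[\lambda])(y'*[\mu])=\sum_wa_{y,y'}^w\,(w*[\lambda])[\mu].$$
Formula (5) also gives $(w*[\lambda])[\mu]=[\lambda](w*[\mu])$. Taking $\mu=0$ shows that $w*[\lambda]=(w*[0])[\lambda]$ for every ordinary $\lambda$.

On the trivial bundle, $\mathbb V(\lambda,\mu,\nu)$ is a quotient of the $\mathfrak g$-coinvariants of the product of the three top spaces. If two of these spaces are finite-dimensional and the third is simple and infinite-dimensional, these coinvariants vanish. If all three are finite-dimensional, the three-point blocks are the usual intertwining operators. So $[\lambda][\mu]=\sum_{\nu\text{ ordinary}}n_{\lambda\mu}^\nu[\nu]$, and hence
$$(w*[\lambda])[\mu]=(w*[0])[\lambda][\mu]=\sum_\nu n_{\lambda\mu}^\nu\,w*[\nu].$$
This proves the first formula of Theorem B.

Finally, let $\sigma$ have length zero. It is represented by an element of $G_{\rm ad}((t))$ normalizing the Iwahori subgroup, and twisting by this element sends $L(\xi)$ to $L(\sigma\cdot\xi)$. Regluing by $\sigma$ at $p_1$ and by $\sigma^{-1}$ at $p_2$ is an automorphism of the stack of topologically trivial parabolic $G_{\rm ad}$-bundles.

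Coinvariants depend only on the adjoint bundle and its flags. So the generic ranks satisfy $[\sigma\cdot\xi][\sigma^{-1}\cdot\eta]=[\xi][\eta]$. Taking $\eta=\sigma\cdot0$ completes the proof. ∎

## 7. Examples

Let $e\in H_2(\mathrm{Gr})$ be the class of the Schubert line, so that $c_{s_0}=e+1$. Put $X=[s_0\cdot0]$.

**The case $\mathfrak{sl}_2$.** The closure of $X_{s_1s_0}$ is a quadric cone, and $c_{s_1s_0}=e^2+3e+1$. Theorem B gives $X^2=1+X+[s_1s_0\cdot0]$, in agreement with [AY, FM].

**Simply laced types of rank at least two.** For each node $i$ adjacent to $0$, the closure of $X_{s_is_0}$ is a plane, and $c_{s_is_0}=[\mathbb P^2]+2e+1$. The class $e^2$ is the sum of the two planes in type $A$, and twice the unique plane in types $D$ and $E$. So at every admissible level,
$$X^2=1+2X+[s_1s_0\cdot0]+[s_rs_0\cdot0]\quad(\text{type }A_r),$$
$$X^2=1+2X+2[s_is_0\cdot0]\quad(\text{types }D,E).$$

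**The case $\mathfrak{sl}_3$ at $k=-3/2$.** The basis of $F$ is $1,J,J^2,X$, where $J=[\sigma\cdot0]$. The relations are $J^3=1$, $JX=X$ and $X^2=1+J+J^2+2X$. Thus $\omega=3+X^2$, and Theorem A gives
$$N_g(0)=12^{g-1}+4^{g-1}+2\cdot3^{g-1}.$$

## 8. The trivial bundle

The sheaves studied in [AL] correspond to the trivial bundle. Their theorem does not extend to all genera, despite Theorem C.

**Proposition 8.** Let $\mathfrak g=\mathfrak{sl}_2$, $k=-1/2$ and $g\ge3$. The sheaf $\mathbb V(0)$ on $\mathcal M_{g,1}$, formed with the trivial bundle, is not coherent.

*Proof.* Let $R=\mathbb C[[\epsilon]]$, with fraction field $K$. Since $g\ge3$, there is a smooth pointed curve over $R$ with a theta characteristic $\kappa$ which has $h^0=0$ generically and $h^0=2$ on the special fibre.

The residue form makes $H=\mathbb C^2\otimes R((t))\,dt^{1/2}$ symplectic. Let $H_+$ and $H_-$ be its regular and polar parts, and let $H_{\rm out}=\mathbb C^2\otimes\Gamma(U_R,\kappa)$. All three are isotropic. Let $\mathcal F$ be the Fock module whose vacuum $\mathbf 1$ is killed by $H_+$. Its even part is $R\otimes V$ [FF].

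Over $K$ we have $H=H_+\oplus H_{\rm out}$. So there is a unique functional $\varphi:\mathcal F\to K$ that kills $H_{\rm out}\mathcal F$ and has $\varphi(\mathbf 1)=1$. The algebra $\mathfrak g_{\rm out}$ normalizes $H_{\rm out}$, so it acts on $\varphi$ by a character. This character is trivial because $\mathfrak g_{\rm out}$ is perfect. Hence $\varphi$ defines a map $\mathbb V_R\to K$.

Lift a nonzero global section on the special fibre to an element $a_++\epsilon a_-\in H_{\rm out}$, with $a_\pm\in H_\pm$. Choose $b\in H_-$ with $[a_+,b]=1$. Then $1+\epsilon\,\varphi(a_-b\mathbf 1)=0$. By polarization, some $b'\in H_-$ has $\varphi(b'^2\mathbf 1)\notin R$. Wick's formula gives
$$\varphi(b'^{2m}\mathbf 1)=(2m-1)!!\,\varphi(b'^2\mathbf 1)^m .$$
These elements have poles of unbounded order. So $\mathbb V_R$ is not finitely generated. ∎
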